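\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Hyp}{\mathsf{H}}
\newcommand{\Step}{\textsc{Step}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Private Mean Estimation of Heavy-Tailed Distributions\\ in Polynomial Time: Higher Moments Do Not Help}
\author{Claude}
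\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove matching upper and lower bounds for polynomial-time mean estimation under pure $\eps$-differential privacy, for distributions on $\R^d$ with bounded $k$-th moments. Suppose that 3-SAT on $N$ clauses requires randomized time $2^{N^{1/2+\Omega(1)}}$. Then, for every fixed $k\ge2$ and every accuracy $\alpha$ between a small constant and $\exp(-(\log d)^{\Omega(1)})$, the polynomial-time sample complexity is
$$n=\Theta\left(\frac{d}{\eps\alpha^2}\right).$$
In contrast, about $d/\alpha^2+d/(\eps\alpha^{k/(k-1)})$ samples are known to suffice in exponential time, or in polynomial time under concentrated differential privacy. Under the stated assumption, this answers negatively the open question of whether the optimal pure-DP rate can be achieved efficiently for $k>2$. The lower bound holds at constant success probability. The upper bound is unconditional, and for $k=2$ it is optimal in all parameters up to a constant factor.
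\end{abstract}

\tableofcontents

\section{Introduction}

How much data does it take to estimate the mean of a high-dimensional distribution under differential privacy (DP)~\cite{DMNS06}? The answer depends on the tails of the distribution. Kamath, Singhal, and Ullman~\cite{KSU20} showed that if every one-dimensional projection has $k$-th central moment at most $1$, and the mean lies in the unit ball, then
\begin{equation}\label{eq:stat}
n=\tilde O\left(\frac{d}{\alpha^2}+\frac{d}{\eps\alpha^{k/(k-1)}}\right)
\end{equation}
samples suffice for Euclidean error $\alpha$ under pure $\eps$-DP. This is optimal up to logarithmic factors~\cite{BD14}. Each additional bounded moment therefore makes privacy cheaper.

The estimator behind~\eqref{eq:stat} takes exponential time. The same paper reaches~\eqref{eq:stat} in polynomial time under the weaker notion of concentrated DP. For pure DP, Hopkins, Kamath, and Majid~\cite{HKM22} later gave a polynomial-time estimator with $\tilde O(d/(\eps\alpha^2))$ samples, which matches~\eqref{eq:stat} when $k=2$. The case $k>2$ has remained open, and is raised explicitly by Agarwal et al.~\cite{AKMMSU25}. This paper addresses the following question.
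\begin{quote}
\emph{Can a polynomial-time, pure-DP estimator benefit from moments beyond the second?}
\end{quote}
We show that, under a worst-case assumption about satisfiability and for a wide range of $\alpha$, it can gain at most a constant factor.

\subsection{Results, Techniques, and Discussion}

Our lower bounds use the following assumption, for any one exponent $\theta\in(1/2,1)$.

\begin{hypothesis}[$\Hyp_\theta$]
No bounded-error randomized algorithm decides satisfiability of 3-CNF formulas with $N$ clauses in time $2^{O(N^\theta)}$.
\end{hypothesis}

We do not assume the Exponential Time Hypothesis, which recent work has been replacing by weaker hypotheses (see, e.g., \cite{KM26}). The hypothesis $\Hyp_{0.51}$ is enough for everything below, and larger $\theta$ only widens the range of $\alpha$.

\begin{theorem}[Theorems~\ref{thm:upper} and~\ref{thm:lower}]\label{thm:main}
Fix $k\ge2$, assume $\Hyp_\theta$, and let $0<\kappa<2-1/\theta$. There is a constant $c_k>0$ such that, for $d^{-O(1)}\le\eps\le1$ and $\exp(-(\log d)^{\kappa/5})\le\alpha\le c_k$,
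$$n=\Theta_k\left(\frac{d}{\eps\alpha^2}\right)$$
samples are necessary and sufficient for a polynomial-time $\eps$-DP algorithm to estimate the mean to within $\alpha$, with probability $2/3$, for every distribution on $\R^d$ with bounded $k$-th moments and mean in the unit ball.
\end{theorem}

In~\cite{KSU20} the lower bound $\Omega(d/(\eps\alpha^2))$ is proved for $k=2$. Theorem~\ref{thm:main} extends it to every $k$ for efficient algorithms. Taking $\eps=\alpha=\exp(-(\log d)^{\kappa/5})$ shows that, for $k>2$, no such algorithm attains~\eqref{eq:stat}, even with arbitrary polylogarithmic factors. So pure and concentrated DP have the same statistical cost for this problem, but different costs in polynomial time. The gap persists for smaller $\alpha$, and for approximate DP with very small $\delta$.

\begin{theorem}[Theorem~\ref{thm:lower}]\label{thm:main-range}
Fix $k>2$, and let $\theta,\kappa,\eps$ be as above. Polynomial-time $\eps$-DP estimators require
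$$
n=\begin{cases}
\Omega_k\!\left(\dfrac{d}{\eps\alpha^{2-o(1)}}\right) & \text{if } \exp(-(\log d)^{\kappa})\le\alpha\le c_k,\\[3mm]
\dfrac{d}{\eps\alpha^{k/(k-1)}}\cdot\exp\big(\Omega_k((\log d)^\kappa)\big) & \text{if } d^{-O(1)}\le\alpha\le\exp(-(\log d)^{\kappa}).
\end{cases}
$$
These bounds, and the lower bound of Theorem~\ref{thm:main}, hold for $(\eps,\delta)$-DP with the leading factor $d$ replaced by $\min\{d,\log(\eps/\delta)\}$, provided this is at least $4$.
\end{theorem}

If $\Hyp_\theta$ holds for every $\theta<1$, then $\kappa$ may be any constant below $1$.

To get a result that is tight up to constants, we also need an upper bound with no logarithmic losses.

\begin{theorem}[Theorem~\ref{thm:upper}]\label{thm:main-upper}
For all $\eps,\alpha\in(0,1]$, $\beta\in(0,1/2]$, and $R\ge1$, there is a polynomial-time $\eps$-DP algorithm that takes
$$n=O\left(\frac{d+\log(1/\beta)}{\eps\alpha^2}+\frac{d\log R}{\eps}\right)$$
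samples from a distribution with covariance at most $I$ and mean $\mu$ with $\|\mu\|\le R$, and returns $\hat\mu$ such that $\|\hat\mu-\mu\|\le\alpha$ with probability at least $1-\beta$.
\end{theorem}

Compared to~\cite{HKM22}, this removes the logarithmic factors and an additive term $\min\{d,\log R\}\log(1/\beta)/\eps$. It matches the lower bound given there. The algorithm follows their strategy of running the exponential mechanism on a semidefinite program, with a different score and a search that can recover from its own errors.

The lower bound is the main contribution, and has two parts. The first shows that \emph{a private estimator can be used to test moment bounds}. Call a centered random vector $Z$ spiked if, in some direction, it is almost constantly $-s$, except on an event of probability about $s^2$. We apply a secret random linear map to $Z$, add noise and a secret shift, and check whether the estimator recovers the shift. If $Z$ has bounded moments, it must. If $Z$ is spiked, then deleting the rare event leaves a distribution that is consistent with $e^{\Omega(d)}$ well-separated shifts, and group privacy forces the estimator to fail unless $\eps s^2n=\Omega(d)$. The exponentially small probability comes from the volume of the set of shifts. This is why we need only constant success probability from the estimator.

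The second part shows that spiked vectors are hard to tell from vectors with bounded moments. Given a graph, we let $Z$ be a list of Hermite polynomials in a Gaussian vector $g$, projected onto a subspace defined by the graph. A large clique yields a unit vector $u$ for which essentially every low-degree polynomial in $\ip{u,g}$ is a linear function of $Z$. We choose a polynomial that approximates the indicator of a Gaussian tail. If there is no large clique, an entropy argument shows that all tensors in the subspace are far from rank one across every bipartition. This makes the $k$-th moment of $Z$, in every direction, comparable to that of a Gaussian.

\begin{remark}[What is not proved]
The ideal statement would assume only $\mathsf{NP}\not\subseteq\mathsf{BPP}$ and would determine the complexity for every $\alpha$. We fall short in both respects. The requirement $\theta>1/2$ is the birthday threshold, which also limits the known constant-factor hardness of the closely related best separable state problem~\cite{HM13,AHR26}. For polynomially small $\alpha$ we prove a gap but do not determine its size. Some restriction on $\alpha$ is needed in Theorem~\ref{thm:main}: clipping and adding Laplace noise has privacy cost about $d^{3/2}/(\eps\alpha^{k/(k-1)})$, which is below $d/(\eps\alpha^2)$ when $k>2$ and $1/\alpha$ is a large enough power of $d$.
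\end{remark}

\subsection{Related Work}

The statistical complexity of our problem is established in~\cite{BD14,KSU20}, and Narayanan~\cite{Nar23} extended the lower bound to approximate DP. Efficient pure-DP estimators with nearly optimal sample complexity are known for $k=2$~\cite{HKM22} and for Gaussians~\cite{HKMN23}.

The closest computational lower bounds come from robust statistics. Georgiev and Hopkins~\cite{GH22} observed that a private estimator with failure probability $\beta$ tolerates about $\log(1/\beta)/\eps$ corrupted samples. Hardness of robust estimation, such as that of Hopkins and Li~\cite{HL19} under the Small Set Expansion Hypothesis, can thus be transferred to private estimators with very small $\beta$. This route says nothing at constant $\beta$. Chen, Ding, Majid, and McKelvie~\cite{CDMM26} use it to give low-degree evidence of a gap for Bayesian mean estimation at $\beta=e^{-\Theta(d)}$, and leave constant $\beta$ open in their setting. We know of no earlier computational lower bound for our problem at constant $\beta$. Our test builds on the packing argument of Hardt and Talwar~\cite{HT10}, in the coupling form of~\cite{ASZ21}.

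Testing moment bounds amounts to approximating a $2\to k$ norm. Barak et al.~\cite{BBHKSZ12}, building on Harrow and Montanaro~\cite{HM13}, proved quasi-polynomial hardness for this norm; see~\cite{HT26} for recent algorithms. We need more than a gap in the norm, namely a spike of a specific shape, so we give a new construction. It borrows symmetric tensor powers and birthday repetition from~\cite{ABDFS09,AIM14,HM13}. Its entropy argument is in the spirit of~\cite{BH13,BKRW17}. The principle that tensors with small flattenings give nearly Gaussian polynomials goes back to~\cite{NP05,Lat06}. In the upper bound, the Gaussian rounding of a semidefinite program follows~\cite{DL22}, and the error-correcting search follows~\cite{FRPU94}.

\section{Preliminaries}

Logarithms are natural unless a base is shown. We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor, $B(c,r)$ for a Euclidean ball, and $\|\xi\|_k=(\E|\xi|^k)^{1/k}$ for a real random variable $\xi$. Standard inequalities are collected in Appendix~\ref{app}.

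\begin{definition}
A random vector $X\in\R^d$ with mean $\mu$ is \emph{$(k,M)$-bounded} if $\|\ip{v,X-\mu}\|_k\le M$ for every unit vector $v$. A \emph{$(k,\alpha)$-estimator} takes $n$ i.i.d.\ samples from any $(k,1)$-bounded distribution with $\|\mu\|\le1$ and returns a point of $B(\mu,\alpha)$ with probability at least $2/3$.
\end{definition}

For $k\ge2$, a $(k,1)$-bounded distribution has covariance at most $I$.

\subsection{Privacy Preliminaries}

\begin{definition}[\cite{DMNS06}]
An algorithm $\cA$ is $(\eps,\delta)$-DP if $\Pr[\cA(X)\in S]\le e^\eps\Pr[\cA(X')\in S]+\delta$ for all events $S$ and all datasets $X,X'$ that differ in one entry. It is $\eps$-DP if $\delta=0$.
\end{definition}

Iterating the definition gives \emph{group privacy}: if $X$ and $X'$ differ in at most $h$ entries, then
\begin{equation}\label{eq:group}
\Pr[\cA(X)\in S]\le e^{\eps h}\big(\Pr[\cA(X')\in S]+\delta/\eps\big).
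\end{equation}
Privacy parameters add under composition. Adaptively running $\eps$-DP algorithms on disjoint parts of a dataset is $\eps$-DP. A statistic has \emph{sensitivity} $\Delta$ if changing one entry changes it by at most $\Delta$. Adding Laplace noise of scale $\Delta/\eps$ to such a statistic is $\eps$-DP.

\begin{lemma}[Exponential Mechanism~\cite{MT07,BST14}; see also~\cite{MV22}]\label{lem:exp}
Suppose $S(v)$ has sensitivity $\Delta$ for each $v\in B(0,3)$. Sampling $v\in B(0,3)$ with density proportional to $\exp(\eps S(v)/(2\Delta))$ is $\eps$-DP. If $S$ is concave and $L$-Lipschitz and $\eps\le1$, one can sample from a density within a factor $e^{\pm\eps'}$ of this one using $\poly(d,L/\Delta,1/\eps')$ operations and evaluations of $S$.
\end{lemma}

\subsection{Complexity Preliminaries}

Throughout, $K=10^5$. The next lemma combines Dinur's quasi-linear PCP~\cite{Din07}, the reduction to clique~\cite{FGLSS96}, and gap amplification by expander walks~\cite{AFWZ95}.

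\begin{lemma}\label{lem:pcp}
There is a polynomial-time map from 3-CNF formulas with $N$ clauses to pairs $(G,m)$, where $N\le m\le N(\log N)^{O(1)}$ and $G$ is a graph with $O(m)$ vertices, with the following property. If the formula is satisfiable, then $G$ has a clique of size $m$. Otherwise every clique of $G$ has size less than $m/K$.
\end{lemma}

We describe algorithms over the reals. In Section~\ref{sec:upper}, convex programs are solved to exponentially small error, and that error is handled as in~\cite{HKM22}. Precision in the lower bound is addressed in Remark~\ref{rem:precision}.

\subsection{Gaussian Polynomials}

Let $g$ be a standard Gaussian vector. Let $\mathrm{He}_j$ be the monic Hermite polynomials, so that the $h_j=\mathrm{He}_j/\sqrt{j!}$ are orthonormal. Let $\Phi_j$ be the random order-$j$ tensor whose entry at $(i_1,\dots,i_j)$ is $(j!)^{-1/2}\prod_i\mathrm{He}_{t_i}(g_i)$, where $t_i$ counts the occurrences of $i$ among $i_1,\dots,i_j$. We use the following standard facts~\cite{Jan97}.
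\begin{enumerate}
\item[(G1)] $\E\Phi_j=0$ for $j\ge1$, and $\|\sum_j\ip{T_j,\Phi_j}\|_2^2\le\sum_j\|T_j\|^2$ for all tensors $T_j$. For a unit vector $u$, $\ip{u^{\otimes j},\Phi_j}=h_j(\ip{u,g})$.
\item[(G2)] A polynomial $F(g)$ of degree at most $j$ satisfies $\|F\|_k\le(k-1)^{j/2}\|F\|_2$ for $k\ge2$.
\item[(G3)] For symmetric tensors $T^{(1)},\dots,T^{(k)}$ of orders $j_1,\dots,j_k$,
$$\E\prod_{x=1}^k\ip{T^{(x)},\Phi_{j_x}}=\sum_e \mathrm{wt}(e)\,\mathrm{val}(e),\qquad \mathrm{wt}(e)=\prod_{x=1}^k\left(\frac{j_x!}{\prod_{y\ne x}e_{xy}!}\right)^{1/2}.$$
The sum is over loopless multigraphs $e$ on $[k]$ with degrees $j_1,\dots,j_k$ and edge multiplicities $e_{xy}$. The number $\mathrm{val}(e)$ is obtained by placing $T^{(x)}$ at vertex $x$ and contracting along the edges.
\end{enumerate}
For a symmetric tensor $T$ of order $j$, let $\|T\|_{(r)}$ be the operator norm of the matrix whose rows are indexed by $r$ of the modes and whose columns are indexed by the other $j-r$.

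\section{Estimating in Polynomial Time with Pure DP}\label{sec:upper}

We first give a private step that either improves an estimate by a constant factor or reports that the estimate is poor. We then iterate it.

\subsection{Technical Lemmata}

Let $J$ be a large absolute constant and $\phi(t,y)=\min\{J,\,t+y/(4J)\}$. For data $x_1,\dots,x_{n_0}\in\R^d$ and $\|v\|\le4$, define
$$S(v)=\max_{U\succeq vv^\top,\ \tr U\le16}\ \sum_{i=1}^{n_0}\phi\big(\ip{x_i,v},\,x_i^\top Ux_i\big)-\frac{n_0}{2}\tr U .$$
The objective is concave and the constraints are convex in $(v,U)$. So $S$ is concave, and it can be evaluated and maximized in polynomial time. If $y\ge t^2$ then $|\phi(t,y)|\le J$, so $S$ has sensitivity $2J$. Also $|S|\le(J+8)n_0$ on $B(0,4)$, so by concavity $S$ is $O(Jn_0)$-Lipschitz on $B(0,3)$. These properties hold for all datasets.

\begin{lemma}\label{lem:score}
Let the $x_i$ be i.i.d.\ with mean $\mu$ and covariance at most $I$, and let $n_0\ge C(d+\log(1/\beta))$ for a large constant $C$. With probability at least $1-\beta$ the following hold.
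\begin{enumerate}
\item If $\|\mu\|\le2$, then $\big|S(v)/n_0-\frac12\|\mu\|^2+\frac12\|v-\mu\|^2\big|\le\frac1{256}$ for all $v\in B(0,3)$.
\item If $\|\mu\|>2$, then $\max_{v\in B(0,3)}S(v)\ge\frac32n_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi_1(t)$ be the projection of $t$ onto $[-J,J]$, and let $\psi_2(t)=\min\{2J,t^2/(4J)\}$. For $y\ge t^2$,
\begin{equation}\label{eq:sandwich}
\psi_1(t)\le\phi(t,y)\le\psi_1(t)+\psi_2(\sqrt y).
\end{equation}
Moreover $|\psi_1(t)-t|\le t^2/J$.

Suppose $\|\mu\|\le2$, so that $\E\ip{x,v}^2\le45$ on $B(0,3)$ and $\E\|x\|^2\le d+4$. By Lemma~\ref{lem:uniform}, if $C$ is large in terms of $J$, then with probability $1-\beta$ and for all $v\in B(0,3)$,
$$\frac1{n_0}\sum_i\psi_1(\ip{x_i,v})=\ip{\mu,v}\pm O(1/J),\qquad \frac1{n_0}\sum_i\psi_2(\ip{x_i,v})=O(1/J).$$
Let $U$ be feasible and $z\sim\cN(0,U)$. A Gaussian exceeds its standard deviation in absolute value with probability more than $1/4$, so $\psi_2(\sqrt{x^\top Ux})\le4\,\E_z\psi_2(\ip{x,z})$. Also $\psi_2(\ip{x,z})\le(1+\|z\|^2)\,\psi_2(\ip{x,z/\|z\|})$ and $\E\|z\|^2\le16$. Hence $\frac1{n_0}\sum_i\psi_2(\sqrt{x_i^\top Ux_i})=O(1/J)$ for every feasible $U$. Now~\eqref{eq:sandwich} gives
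$$S(v)/n_0=\ip{\mu,v}-\tfrac12\|v\|^2\pm O(1/J),$$
using $\tr U\ge\|v\|^2$ for the upper bound and $U=vv^\top$ for the lower bound. This is Part~1, for $J$ large.

If $\|\mu\|>2$, take $v=4\mu/\|\mu\|^2$ and $U=vv^\top$. Then $\|v\|\le2$, $\ip{\mu,v}=4$, and $\E\ip{x,v}^2\le20$. By~\eqref{eq:sandwich} and Hoeffding's inequality, $S(v)/n_0\ge4-2-O(1/J)\ge3/2$ with probability $1-\beta$.
\end{proof}

\begin{lemma}\label{lem:step}
There is a polynomial-time $\eps$-DP algorithm $\Step_\beta$ that takes $n_0=O((d+\log(1/\beta))/\eps)$ samples and returns either $\bot$ or a point $v\in B(0,3)$. If the samples are i.i.d.\ with mean $\mu$ and covariance at most $I$, then with probability at least $1-\beta$ the call is \emph{good}: either it returns $\bot$ and $\|\mu\|>1$, or it returns $v$ with $\|v-\mu\|\le1/4$.
\end{lemma}
\begin{proof}
Add Laplace noise of scale $4J/\eps$ to $\max_{B(0,3)}S$. If the result exceeds $n_0$, return $\bot$. Otherwise return $v\in B(0,3)$ sampled from a density within $e^{\pm\eps/8}$ of the one proportional to $\exp(\eps S(v)/(16J))$.

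\smallskip\noindent\textbf{Privacy:} The test is $\eps/2$-DP. By Lemma~\ref{lem:exp}, the sampling is $(\eps/4+2\cdot\eps/8)$-DP.

\smallskip\noindent\textbf{Accuracy:} Assume the conclusion of Lemma~\ref{lem:score}, with $\beta/3$ in place of $\beta$. Except with probability $\beta/3$, the noise is at most $n_0/4$ in absolute value. The test then returns $\bot$ if $\|\mu\|>2$, and does not if $\|\mu\|\le1$. If $\|\mu\|\le2$, every point of $B(\mu,1/8)$ has score at least $n_0/64$ higher than every point outside $B(\mu,1/4)$. Comparing volumes, $v\notin B(\mu,1/4)$ with probability at most $e^{\eps/8}\,24^d\exp(-\eps n_0/(1024J))\le\beta/3$.
\end{proof}

\subsection{The Algorithm}

Round $R$ up to a power of two. Every call to $\Step$ below uses fresh samples.
\begin{enumerate}
\item \emph{Search.} Set $(c,r)=(0,R)$. Repeat $T=\lceil10(\log_2R+2)+\log(2/\beta)/d\rceil$ times: run $\Step_{e^{-60d}}$ on samples $(x-c)/r$. If it returns $\bot$, double $r$. If it returns $v$, replace $(c,r)$ by $(c+rv,\max\{1,r/2\})$. In either case, record the resulting $c$.
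\item \emph{Select.} Set $c$ to a recorded point that is within $1/2$ of more than half of the recorded points, or to $0$ if there is none.
\item \emph{Refine.} Let $j^*=\lceil\log_2(1/\alpha)\rceil$. For $j=0,\dots,j^*-1$, run $\Step_{\beta2^{j-j^*-1}}$ on samples $2^j(\bar x-c)$, where each $\bar x$ is the average of $4^j$ data points. If it returns $v$, add $2^{-j}v$ to $c$. Finally, output $c$.
\end{enumerate}

\begin{theorem}\label{thm:upper}
This algorithm is $\eps$-DP, runs in polynomial time, and uses $O\big(\frac{d+\log(1/\beta)}{\eps\alpha^2}+\frac{d\log R}{\eps}\big)$ samples. If the data are i.i.d.\ with covariance at most $I$ and mean $\mu\in B(0,R)$, its output is in $B(\mu,\alpha)$ with probability at least $1-\beta$.
\end{theorem}
\begin{proof}
The search uses $O(Td/\eps)$ samples. The refinement uses $\sum_j4^j\cdot O((d+\log(1/\beta)+j^*-j)/\eps)$ samples. Together these give the stated bound.

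\smallskip\noindent\textbf{Privacy:} Each data point affects one input to one call of $\Step$.

\smallskip\noindent\textbf{Accuracy:} The inputs to every call have covariance at most $I$. During the search, consider the potential
$$\Psi=\log_2r+2\log_2\max\{1,\,2\|\mu-c\|/r\}\ge0,$$
which starts at no more than $\log_2R+2$. A good call that returns $\bot$ has $\|\mu-c\|>r$, and decreases $\Psi$ by $1$. A good call that returns $v$ makes the second term of $\Psi$ zero. If $r\ge2$ it decreases $\Psi$ by at least $1$. If $r=1$ it does not increase $\Psi$, and it records a point of $B(\mu,1/4)$. Any call increases $\Psi$ by at most $2\log_214<8$, since $c$ moves by at most $3r$ and $r$ changes by a factor of at most $2$.

So if $F$ calls are not good, at most $\log_2R+2+9F$ recorded points lie outside $B(\mu,1/4)$. We have $\Pr[F>T/30]\le2^Te^{-2dT}\le\beta/2$. Otherwise at most $0.4T$ recorded points lie outside $B(\mu,1/4)$, and the selected point is within $3/4$ of $\mu$.

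With probability at least $1-\beta/2$ all refinement calls are good. By induction, $\|\mu-c\|\le2^{-j}$ before call $j$. That call therefore returns some $v$, which reduces the error to at most $2^{-j}/4$. The final error is at most $2^{-j^*}\le\alpha$.
\end{proof}

\section{Lower Bounds for Polynomial-Time Estimators}\label{sec:lower}

\begin{theorem}\label{thm:lower}
Fix $k\ge2$ and rationals $\theta\in(1/2,1)$ and $0<\kappa<2-1/\theta$, and assume $\Hyp_\theta$. There is $c>0$, depending only on $k$, such that the following holds. Let $\alpha,\eps,\delta,n$ be functions of $d$, computable in time $\poly(d)$, with
$$d^{-O(1)}\le\alpha\le c,\qquad d^{-O(1)}\le\eps\le1,\qquad \Lambda:=\min\{d,\log(\eps/\delta)\}\ge4 .$$
Suppose an algorithm with running time $\poly(n,d)$ is an $(\eps,\delta)$-DP $(k,\alpha)$-estimator for all large $d$. Then each of the following conclusions holds for infinitely many $d$, provided its condition holds for all large $d$.
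\begin{enumerate}
\item[(a)] If $\log(1/\alpha)\le(\log d)^{\kappa/5}$, then $n\ge c\Lambda/(\eps\alpha^2)$.
\item[(b)] If $\log(1/\alpha)\le(\log d)^{\kappa}$, then $n\ge c\Lambda/(\eps\alpha^{2-o(1)})$.
\item[(c)] If $\log(1/\alpha)\ge(\log d)^{\kappa}$ and $k>2$, then $n\ge\dfrac{\Lambda}{\eps\alpha^{k/(k-1)}}\exp\Big(\dfrac{k-2}{3(k-1)}(\log d)^\kappa\Big)$.
\end{enumerate}
\end{theorem}

For pure DP, $\Lambda=d$.

\subsection{From Estimators to Tests}

\begin{definition}
A random vector $Z\in\R^d$ is \emph{$(s,\eta)$-spiked} if $\E\min\{1,|\ip{v,Z}+s|\}\le\eta$ for some unit vector $v$.
\end{definition}

The parameter $p$ in the next lemma is needed only for Part~(c), and may be read as $1$.

\begin{lemma}\label{lem:test}
Let $k\ge2$, $M\ge2+\sqrt k$, $s,p\in(0,1]$, and $\alpha=p^{1-1/k}s/(224M)$. Let $\cA$ be an $(\eps,\delta)$-DP $(k,\alpha)$-estimator with $\Lambda\ge4$ and
$$n\le\frac{\Lambda}{20\,\eps p\eta}.$$
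There is a test that takes $n$ samples of a mean-zero vector $Z\in\R^d$, calls $\cA$ once, and otherwise runs in time $\poly(n,d)$. As $d\to\infty$, it accepts with probability at least $2/3-o(1)$ if $Z$ is $(k,M)$-bounded, and at most $0.38+o(1)$ if $Z$ is $(s,\eta)$-spiked.
\end{lemma}
\begin{proof}
Draw a $d\times d$ matrix $A$ with i.i.d.\ $\cN(0,1/d)$ entries, and a shift $\zeta\sim\cN(0,s^2I/d)$. Put $\gamma=1/(16M)$. Keeping $A$ and $\zeta$ fixed, run $\cA$ on $n$ independent copies of
$$Y=\gamma p^{-1/k}\,B\cdot(\zeta+AZ+\Gamma),\qquad B\sim\mathrm{Bernoulli}(p),\quad\Gamma\sim\cN(0,I).$$
The mean of $Y$ is $\gamma p^{1-1/k}\zeta$. Accept if the output is within $2\alpha$ of this mean. Equivalently, accept if the output divided by $\gamma p^{1-1/k}$ is within $s/7$ of $\zeta$. With probability $1-o(1)$ we have $\|A\|_{\mathrm{op}}\le3$ and $\|\zeta\|\le2$.

\smallskip\noindent\textbf{Bounded case:} On that event, every unit $v$ has $\|\ip{v,Y}\|_k\le\gamma(2+3M+\sqrt k)\le1/4$. So $Y$ is $(k,1/2)$-bounded and its mean has norm at most $1/4$. The guarantee of $\cA$ applies.

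\smallskip\noindent\textbf{Spiked case:} Let $v$ witness the spike, and define
$$\xi=\ip{v,Z}+s,\qquad y=Av,\qquad A_\perp=A(I-vv^\top),\qquad\zeta'=\zeta-sy .$$
Then $Y=\gamma p^{-1/k}B\cdot(\zeta'+A_\perp Z+\Gamma+\xi y)$. Let $Y^0$ be the same expression without the term $\xi y$.

First suppose the test were run on copies of $Y^0$. Their law depends only on $(\zeta',A_\perp)$. The variables $\zeta$, $y$, and $A_\perp$ are independent, and $sy$ has the same law as $\zeta$. So given $(\zeta',A_\perp)$ and the output of $\cA$, the shift $\zeta$ has law $\cN(\zeta'/2,\,s^2I/(2d))$. Its density is at most $(\pi s^2/d)^{-d/2}$. A ball of radius $s/7$ has volume at most $(2\pi es^2/(49d))^{d/2}$. Hence the test would accept with probability at most $(2e/49)^{d/2}\le e^{-d}$.

Now fix $A$ and $\zeta$ with $\|y\|\le2$, which holds with probability $1-o(1)$. The total variation distance between $\cN(0,I)$ and $\cN(\xi y,I)$ is at most $\min\{1,|\xi|\}$. So $Y$ and $Y^0$ can be coupled to differ with probability at most $p\eta$. By Markov's inequality, the two coupled datasets differ in at most $10p\eta n\le\Lambda/(2\eps)$ entries, except with probability $0.1$. Apply~\eqref{eq:group} and average over $A$ and $\zeta$. The test accepts with probability at most
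\[
o(1)+0.1+e^{\Lambda/2}\big(e^{-d}+\delta/\eps\big)\le o(1)+0.1+2e^{-\Lambda/2}\le0.38+o(1).\qedhere
\]
\end{proof}

\begin{remark}\label{rem:precision}
In a bit model, round each copy of $Y$ to a grid of mesh $2^{-d}$. This moves the mean and the moment norms by at most $O(\sqrt d\,2^{-d})$, which the slack in the bounded case absorbs when $\alpha\ge d^{-O(1)}$. The spiked case is unaffected, since rounding acts on each sample separately. Because of the noise $\Gamma$, computing with $\poly(d)$ bits samples the rounded vectors used below to exponentially small total variation error.
\end{remark}

\subsection{Technical Lemmata}

Fix a graph $G$ with vertex set $V$, and an integer $m$. The number of \emph{repeats} of a tuple in $V^L$ is $L$ minus its number of distinct entries. Call the tuple \emph{admissible} if every two entries are equal or adjacent and it has at most $8L^2/m$ repeats. Let $W_L$ be the space of symmetric tensors $T\colon V^L\to\R$ that vanish on inadmissible tuples. The orthogonal projection $\Pi_L$ onto $W_L$ averages over permutations and then zeroes the inadmissible entries.

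A random tuple from a clique of size $m$ is usually admissible. A random tuple from a much smaller clique has too many repeats. The first lemma says that, without a large clique, nothing in $W_L$ is close to a product.

\begin{lemma}\label{lem:flat}
Suppose every clique of $G$ has size less than $m/K$. Let $L=a+b\le m/K$ with $1\le a\le b$. Then every $T\in W_L$ satisfies $\|T\|_{(a)}\le e^{-ab/m}\|T\|$.
\end{lemma}
\begin{proof}
Let $\tau=b/m\le1/K$ and $\|T\|=1$, and suppose that $\|T\|_{(a)}>e^{-a\tau}$. We will find a large clique.

The distribution $P=T^2$ on $V^L$ is exchangeable and supported on admissible tuples. Squaring the entries of the top singular vectors gives a product distribution $Q$ on $V^a\times V^b$ with $\mathcal B:=\sum\sqrt{PQ}>e^{-a\tau}$. Let $\nu=\sqrt{PQ}/\mathcal B$, and draw $(X,Y)\in V^a\times V^b$ from $\nu$. This pair is always admissible. We have
$$\KL(\nu\|P)+\KL(\nu\|Q)=2\log(1/\mathcal B)\le2a\tau .$$
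In particular, $\KL(\nu\|P)\le2a\tau$ and $I(X;Y)\le\KL(\nu\|Q)\le2a\tau$. Say that a vertex \emph{conflicts} with a tuple if it is equal or non-adjacent to some entry. Let $\mathsf M$ be the multiset of all $L$ entries of $(X,Y)$.

\smallskip\noindent\emph{Step 1: there are few conflicts.} Let $H$ count the indices $i\le a$ such that $X_i$ has multiplicity at least $2$ in $\mathsf M$. At most a $16L/m\le32\tau$ fraction of the elements of $\mathsf M$ have this property. Under $P$ and given $\mathsf M$, the tuple $X$ is a sample from $\mathsf M$ without replacement. So $\E_Pe^H\le(1+32\tau(e-1))^a\le e^{55a\tau}$ by Lemma~\ref{lem:tails}, and $\E_\nu H\le57a\tau$ by Lemma~\ref{lem:dv}. By admissibility, $X_i$ conflicts with $Y$ only if it occurs in $Y$. Therefore
$$\sum_{i\le a}\Pr[X_i\text{ conflicts with }Y]\le57a\tau .$$

\smallskip\noindent\emph{Step 2: there are few conflicts after decoupling.} Given $X_{<i}$, let $p_i$ be the conditional law of $X_i$, and let $\pi_i(x)$ be the conditional probability that $x$ conflicts with $Y$. Put $\bar\pi_i=\E_{x\sim p_i}\pi_i(x)$. Apply Lemma~\ref{lem:dv} to minus the indicator of a conflict, comparing the law of $(X_{\le i},Y)$ with the law in which $X_i$ and $Y$ are independent given $X_{<i}$. This gives
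$$(1-1/e)\,\E\bar\pi_i\le\Pr[X_i\text{ conflicts with }Y]+I(X_i;Y\mid X_{<i}).$$
Summing with the chain rule, $\sum_i\E\bar\pi_i\le59a\tau/(1-1/e)\le94a\tau$.

\smallskip\noindent\emph{Step 3: $X_i$ resembles an entry of $Y$.} Given $X_{<i}$, let $\tilde p_i$ be the conditional law under $\nu$ of a uniformly chosen one of $X_i,\dots,X_a,Y_1,\dots,Y_b$. Under $P$ and given $(\mathsf M,X_{<i})$, the entry $X_i$ is uniform on the multiset $\mathsf M\setminus X_{<i}$. Use the chain rule for $\KL(\nu\|P)$, revealing $\mathsf M$ first, and then average over $\mathsf M$ using joint convexity. This gives
$$\sum_i\E\,\KL(p_i\|\tilde p_i)\le\KL(\nu\|P)\le2a\tau .$$

\smallskip\noindent\emph{Step 4: a clique.} By Steps 2 and 3, we may fix $i$ and a value of $X_{<i}$ such that $\bar\pi_i+\KL(p_i\|\tilde p_i)\le100\tau$. Condition on this value. Call a vertex $x$ \emph{safe} if $\pi_i(x)\le1600\tau$. By Markov's inequality, unsafe vertices have $p_i$-mass at most $1/16$. By Pinsker's inequality they have $\tilde p_i$-mass at most $1/16+\sqrt{50\tau}\le1/8$. Since $b\ge L/2$, a uniformly chosen entry of $Y$ is safe with probability at least $3/4$.

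Take $t=\lfloor1/(5000\tau)\rfloor\ge1/(10^4\tau)$ independent copies of $Y$. Keep each entry that is safe and does not conflict with any other copy. A safe entry is discarded with probability at most $1600\tau t\le1/3$. So for some outcome at least $tb/2$ entries are kept. Kept entries from different copies are distinct and adjacent. Kept entries from one copy are equal or adjacent, and include at most $8L^2/m\le32\tau b\le b/4$ repeats. They therefore form a clique of size at least $tb/4\ge m/40000>m/K$, a contradiction.
\end{proof}

The second lemma turns such bounds into moment bounds. Very unbalanced flattenings only need to be polynomially small in the degree, which is what allows $\alpha$ to be so small in Theorem~\ref{thm:lower}.

\begin{lemma}\label{lem:moments}
Let $k$ be even and $\sigma=(\ell+1)^{-2k^2}$. For $1\le j\le\ell$, let $T_j$ be a symmetric tensor of order $j$ with $\|T_j\|_{(r)}\le\sigma^r\|T_j\|$ for all $1\le r\le j/2$. If $\sum_j\|T_j\|^2\le1$, then $F=\sum_j\ip{T_j,\Phi_j}$ satisfies $\|F\|_k\le\sqrt k$.
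\end{lemma}
\begin{proof}
By (G3), $\E F^k$ is the sum of $\mathrm{wt}(e)\,\mathrm{val}(e)$ over loopless multigraphs on $[k]$ with all degrees $j_x$ in $[1,\ell]$, where $T_{j_x}$ sits at vertex $x$. There are at most $(\ell+1)^{k^2/2}$ of these. Let $r_x=j_x-\max_ye_{xy}$ and $r=\max_xr_x$.

If $r=0$, then $e$ is a perfect matching with multiplicities, and has weight $1$. These terms sum to $(k-1)!!\,(\sum_j\|T_j\|^2)^{k/2}\le(k-1)!!$.

Suppose $r\ge1$. Each multinomial coefficient in $\mathrm{wt}(e)$ is at most $\ell^{r_x}$, so $\mathrm{wt}(e)\le\ell^{kr/2}$. Choose $x$ with $r_x=r$. Assign the other vertices one at a time to two groups, always to a group that currently has no more edges to $x$ than the other. The two edge counts end up differing by at most $\max_ye_{xy}$, so the smaller count $r'$ is at least $r/2$.

Contract the tensors within each group. Contraction is submultiplicative in the Euclidean norm, so this gives two tensors $A$ and $A'$ of norm at most $1$. Let $z$ range over the indices on the edges between the groups. Then $\mathrm{val}(e)=\sum_z\ip{A_z,T_{j_x}A'_z}$, where $T_{j_x}$ is flattened according to the groups. By Cauchy--Schwarz, $|\mathrm{val}(e)|\le\|T_{j_x}\|_{(r')}\le\sigma^{r/2}$.

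Each term with $r\ge1$ is thus at most $(\ell+1)^{(k/2-k^2)r}\le(\ell+1)^{-k^2/2}$ in absolute value. Altogether, $\E F^k\le(k-1)!!+1\le k^{k/2}$.
\end{proof}

The last lemma supplies the spike.

\begin{lemma}\label{lem:bump}
Let $s=e^{-\lambda/2}\le1/6$, $w\in(0,1/2]$, and $\ell=\lceil2\lambda/w^2\rceil$. There is a function $f=\sum_{j\ge0}c_jh_j\ge0$ such that, for $z\sim\cN(0,1)$,
$$c_0=s,\qquad\sum_jc_j^2\le1,\qquad c_j^2\le s\,3^j,\qquad\sum_{j>\ell}c_j^2\le s^4,\qquad\E\min\{1,f(z)\}\le2s^2e^{8w\lambda}.$$
\end{lemma}
\begin{proof}
Let $\mathcal Q(t)=\Pr[z\ge t]$, and choose $t$ with $\mathcal Q(t)=s^2$. Then $1\le t\le\sqrt{2\lambda}$. Put $\rho=\sqrt{1-w^2}$ and
$$f(z)=s^{-1}\mathcal Q\big((t-\rho z)/w\big).$$
This is the Ornstein--Uhlenbeck smoothing, with correlation $\rho$, of the unit-norm function $s^{-1}\mathbf 1_{z\ge t}$. Hence $c_j=\rho^js^{-1}\E[\mathbf 1_{z\ge t}\,h_j(z)]$. The first two claims follow, and so does $\sum_{j>\ell}c_j^2\le\rho^{2\ell}\le e^{-2\lambda}=s^4$. By H\"older's inequality and (G2), $|c_j|\le s^{-1}s^{3/2}\|h_j\|_4\le s^{1/2}3^{j/2}$.

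For the last claim we use Lemma~\ref{lem:gauss}. If $\rho z\le(1-2w)t$, then $f(z)\le\mathcal Q(2t)/s\le2s^3\le s^2$. The complementary event has probability at most $\mathcal Q(t-2wt)\le s^2e^{4wt^2}\le s^2e^{8w\lambda}$.
\end{proof}

\subsection{The Reduction}

\begin{proposition}\label{prop:reduction}
For every even $k$ there is a constant $C_k$ such that the following holds. Let $G$ have at most $m^2$ vertices, where $m\ge3$. Let $s=e^{-\lambda/2}\le1/(3k)$ and $w\in(0,1/2]$, and suppose
\begin{equation}\label{eq:size}
C_k\,\frac{\sqrt{\lambda m}\,(\log m)^{3/2}}{w^2}\le\log d\le m .
\end{equation}
Then one can sample, in time $\poly(d)$, a mean-zero vector $Z\in\R^d$ with these properties.
\begin{enumerate}
\item If $G$ has a clique of size $m$, then $Z$ is $(s,\,4s^2e^{8w\lambda})$-spiked.
\item If every clique of $G$ has size less than $m/K$, then $Z$ is $(k,\,4\sqrt k)$-bounded.
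\end{enumerate}
\end{proposition}
\begin{proof}
Set
$$\ell=\left\lceil\frac{2\lambda}{w^2}\right\rceil,\qquad j_0=\left\lfloor\frac{\lambda}{2\log(3k)}\right\rfloor\ge1,\qquad\omega=k^{-j_0/2},\qquad q=\left\lceil2k\sqrt{\frac{m\log m}{j_0}}\,\right\rceil .$$
Condition~\eqref{eq:size} implies $\lambda\le m$, and so $q\ell=O_k(\sqrt{\lambda m\log m}/w^2)$. If $C_k$ is large, it follows that $q\ell\le\log d/(K\log m)$. In particular $q\ell\le m/K$, $\ell+1\le m$, and $\sum_{j\le\ell}|V|^{qj}<d$.

Let $g$ be a standard Gaussian vector indexed by $V^q$. Its tensor $\Phi_j$ is indexed by $(V^q)^j=V^{qj}$. Define
$$Z=2\,\big(\omega\Phi_1,\ \dots,\ \omega\Phi_{j_0},\ \Pi_{q(j_0+1)}\Phi_{j_0+1},\ \dots,\ \Pi_{q\ell}\Phi_\ell,\ 0,\dots,0\big)\in\R^d,$$
with at least one zero coordinate at the end. This has mean zero. It can be sampled in time $\poly(d)$, since averaging over permutations only requires grouping tuples by their multisets.

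\smallskip\noindent\textbf{Completeness:} Let $\mathcal C$ be a clique of size $m$, and let $u=(\mathbf 1_{\mathcal C}/\sqrt m)^{\otimes q}$, a unit vector. Fix $j_0<j\le\ell$ and put $L=qj$. The tensor $u^{\otimes j}$ is symmetric in all $L$ coordinates, and its squared entries form the uniform distribution on $\mathcal C^L$. The number of repeats of a tuple from this distribution is stochastically dominated by $\mathrm{Bin}(L,L/m)$. By Lemma~\ref{lem:tails},
\begin{equation}\label{eq:proj}
\|u^{\otimes j}-\Pi_Lu^{\otimes j}\|^2\le e^{-8L^2/m}\le e^{-32k^2j_0}\le e^{-2\lambda}=s^4,
\end{equation}
where we used $j_0\ge\lambda/(4\log(3k))$.

Take $f=\sum_jc_jh_j$ from Lemma~\ref{lem:bump}. Let $v$ have blocks $v_j=c_ju^{\otimes j}/(2\omega)$ for $1\le j\le j_0$, and $v_j=c_ju^{\otimes j}/2$ for $j_0<j\le\ell$. Since $(3k)^{j_0}\le1/s$,
$$\sum_j\|v_j\|^2\le\frac14\Big(s\,k^{j_0}\sum_{j\le j_0}3^j+1\Big)\le\frac14\Big(\frac32+1\Big)<1 .$$
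Complete $v$ to a unit vector using a coordinate on which $Z$ is zero. By (G1), \eqref{eq:proj}, and Lemma~\ref{lem:bump},
$$\big\|\ip{v,Z}+s-f(\ip{u,g})\big\|_2^2\le\sum_{j>\ell}c_j^2+s^4\sum_{j_0<j\le\ell}c_j^2\le2s^4 .$$
Hence $\E\min\{1,|\ip{v,Z}+s|\}\le2s^2e^{8w\lambda}+2s^2\le4s^2e^{8w\lambda}$.

\smallskip\noindent\textbf{Soundness:} Let $v$ be any unit vector, with blocks $v_j$, and let $T_j=\Pi_{qj}v_j$ for $j>j_0$. Then
$$\tfrac12\ip{v,Z}=\omega\sum_{j\le j_0}\ip{v_j,\Phi_j}+\sum_{j>j_0}\ip{T_j,\Phi_j}.$$
By (G1) and (G2), the first term has $k$-norm at most $\omega(k-1)^{j_0/2}\le1$.

For the second term, view $T_j$ as a symmetric tensor of order $j$ whose modes are indexed by $V^q$. For $1\le r\le j/2$, apply Lemma~\ref{lem:flat} with $a=qr$ and $b=q(j-r)\ge qj_0/2$. It shows that the flattening with $r$ of these modes on one side has operator norm at most
$$\exp\Big(-\frac{q^2j_0\,r}{2m}\Big)\|T_j\|\le m^{-2k^2r}\|T_j\|\le(\ell+1)^{-2k^2r}\|T_j\| .$$
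By Lemma~\ref{lem:moments}, the second term has $k$-norm at most $\sqrt k$. Thus $\|\ip{v,Z}\|_k\le2(1+\sqrt k)\le4\sqrt k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\bar k$ be the least even integer that is at least $k$, and let $M=4\sqrt{\bar k}$. Fix a rational $\kappa'$ with $\kappa<\kappa'<2-1/\theta$. For each large $d$, choose $s$ and $p$ as follows.
\begin{itemize}
\item In Parts (a) and (b), let $p=1$ and $s=224M\alpha$.
\item In Part (c), let $s=\exp(-(\log d)^\kappa/2)$ and $p=(224M\alpha/s)^{k/(k-1)}$, which is at most $1$ for large $d$.
\end{itemize}
In all cases $\alpha=p^{1-1/k}s/(224M)$, and $s\le1/(3\bar k)$ if $c$ is small enough. Put
$$\lambda=2\log(1/s)\le2(\log d)^\kappa,\qquad w=\big(\lambda/(\log d)^{\kappa'}\big)^{1/4}=o(1),\qquad\eta=4s^2e^{8w\lambda}=4s^{2-16w}.$$
We claim that $n>\Lambda/(20\eps p\eta)$ for infinitely many $d$.

Suppose not. Then $n\le\poly(d)$. Given a formula with $N$ clauses, compute $(G,m)$ from Lemma~\ref{lem:pcp} and set $d=2^{\lceil N^\theta\rceil}$. Then $m=(\log d)^{1/\theta+o(1)}$. The left side of~\eqref{eq:size} equals $(\log d)^{1/(2\theta)+\kappa'/2+o(1)}$, and this exponent is less than $1$. So for large $N$, Proposition~\ref{prop:reduction} applies with moment order $\bar k$. It gives a vector $Z$ that is $(s,\eta)$-spiked if the formula is satisfiable and $(k,M)$-bounded otherwise. A constant number of independent runs of the test in Lemma~\ref{lem:test} decides which case holds, with bounded error. This takes time $\poly(d)=2^{O(N^\theta)}$, contradicting $\Hyp_\theta$. The claim follows.

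It remains to evaluate $1/(p\eta)$. In Part (a), $w\lambda=\lambda^{5/4}/(\log d)^{\kappa'/4}=o(1)$, so $1/(p\eta)=\Omega_k(\alpha^{-2})$. In Part (b), $1/(p\eta)=\Omega_k(\alpha^{-2+16w})$. In Part (c),
\[
\frac1{p\eta}=\Omega_k\Big(\alpha^{-\frac k{k-1}}\,s^{-\frac{k-2}{k-1}+16w}\Big)=\alpha^{-\frac k{k-1}}\exp\Big(\Big(\frac{k-2}{2(k-1)}-o(1)\Big)(\log d)^\kappa\Big).\qedhere
\]
\end{proof}

\addcontentsline{toc}{section}{References}
\begin{thebibliography}{AKM$^+$25}\small

\bibitem[ABD$^+$09]{ABDFS09} S.~Aaronson, S.~Beigi, A.~Drucker, B.~Fefferman, and P.~Shor. The power of unentanglement. \emph{Theory of Computing}, 2009.
\bibitem[AFWZ95]{AFWZ95} N.~Alon, U.~Feige, A.~Wigderson, and D.~Zuckerman. Derandomized graph products. \emph{Computational Complexity}, 1995.
\bibitem[AHR26]{AHR26} P.~Anderson, S.~B.~Hopkins, and A.~Rajaraman. A simple algorithm for best separable state. arXiv:2608.10147, 2026.
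\bibitem[AIM14]{AIM14} S.~Aaronson, R.~Impagliazzo, and D.~Moshkovitz. AM with multiple Merlins. In \emph{CCC}, 2014.
\bibitem[AKM$^+$25]{AKMMSU25} S.~Agarwal, G.~Kamath, M.~Majid, A.~Mouzakis, R.~Silver, and J.~Ullman. Private mean estimation with person-level differential privacy. In \emph{SODA}, 2025. arXiv:2405.20405.
\bibitem[ASZ21]{ASZ21} J.~Acharya, Z.~Sun, and H.~Zhang. Differentially private Assouad, Fano, and Le Cam. In \emph{ALT}, 2021.
\bibitem[BBH$^+$12]{BBHKSZ12} B.~Barak, F.~Brand\~ao, A.~Harrow, J.~Kelner, D.~Steurer, and Y.~Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. In \emph{STOC}, 2012.
\bibitem[BD14]{BD14} R.~F.~Barber and J.~C.~Duchi. Privacy and statistical risk: formalisms and minimax bounds. arXiv:1412.4451, 2014.
\bibitem[BH13]{BH13} F.~Brand\~ao and A.~Harrow. Quantum de Finetti theorems under local measurements with applications. In \emph{STOC}, 2013.
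\bibitem[BKRW17]{BKRW17} M.~Braverman, Y.~K.~Ko, A.~Rubinstein, and O.~Weinstein. ETH hardness for densest-$k$-subgraph with perfect completeness. In \emph{SODA}, 2017.
\bibitem[BLM13]{BLM13} S.~Boucheron, G.~Lugosi, and P.~Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem[BST14]{BST14} R.~Bassily, A.~Smith, and A.~Thakurta. Private empirical risk minimization: efficient algorithms and tight error bounds. In \emph{FOCS}, 2014.
\bibitem[CDMM26]{CDMM26} S.~Chen, J.~Ding, M.~Majid, and W.~McKelvie. Computation-utility-privacy tradeoffs in Bayesian estimation. arXiv:2603.18254, 2026.
\bibitem[Din07]{Din07} I.~Dinur. The PCP theorem by gap amplification. \emph{J.~ACM}, 2007.
\bibitem[DL22]{DL22} J.~Depersin and G.~Lecu\'e. Robust sub-Gaussian estimation of a mean vector in nearly linear time. \emph{Annals of Statistics}, 2022.
\bibitem[DMNS06]{DMNS06} C.~Dwork, F.~McSherry, K.~Nissim, and A.~Smith. Calibrating noise to sensitivity in private data analysis. In \emph{TCC}, 2006.
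\bibitem[FGL$^+$96]{FGLSS96} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J.~ACM}, 1996.
\bibitem[FRPU94]{FRPU94} U.~Feige, P.~Raghavan, D.~Peleg, and E.~Upfal. Computing with noisy information. \emph{SIAM J.~Computing}, 1994.
\bibitem[GH22]{GH22} K.~Georgiev and S.~B.~Hopkins. Privacy induces robustness: information-computation gaps and sparse mean estimation. In \emph{NeurIPS}, 2022.
\bibitem[HKM22]{HKM22} S.~B.~Hopkins, G.~Kamath, and M.~Majid. Efficient mean estimation with pure differential privacy via a sum-of-squares exponential mechanism. In \emph{STOC}, 2022.
\bibitem[HKMN23]{HKMN23} S.~B.~Hopkins, G.~Kamath, M.~Majid, and S.~Narayanan. Robustness implies privacy in statistical estimation. In \emph{STOC}, 2023.
\bibitem[HL19]{HL19} S.~B.~Hopkins and J.~Li. How hard is robust mean estimation? In \emph{COLT}, 2019.
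\bibitem[HM13]{HM13} A.~Harrow and A.~Montanaro. Testing product states, quantum Merlin-Arthur games and tensor optimization. \emph{J.~ACM}, 2013.
\bibitem[Hoe63]{Hoe63} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{JASA}, 1963.
\bibitem[HT10]{HT10} M.~Hardt and K.~Talwar. On the geometry of differential privacy. In \emph{STOC}, 2010.
\bibitem[HT26]{HT26} S.~B.~Hopkins and S.~Tiegel. Algorithms with polynomially-improved approximation factors for the $2\to q$ norm, and applications. arXiv:2605.25303, 2026.
\bibitem[Jan97]{Jan97} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem[KM26]{KM26} Karthik~C.~S. and D.~Minzer. Almost optimal lower bounds under Almost ETH for approximating Euclidean $k$-means. arXiv:2611.14892, 2026.
\bibitem[KSU20]{KSU20} G.~Kamath, V.~Singhal, and J.~Ullman. Private mean estimation of heavy-tailed distributions. In \emph{COLT}, 2020. arXiv:2002.09464.
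\bibitem[Lat06]{Lat06} R.~Lata{\l}a. Estimates of moments and tails of Gaussian chaoses. \emph{Annals of Probability}, 2006.
\bibitem[MT07]{MT07} F.~McSherry and K.~Talwar. Mechanism design via differential privacy. In \emph{FOCS}, 2007.
\bibitem[MV22]{MV22} O.~Mangoubi and N.~K.~Vishnoi. Sampling from log-concave distributions with infinity-distance guarantees. In \emph{NeurIPS}, 2022.
\bibitem[Nar23]{Nar23} S.~Narayanan. Better and simpler lower bounds for differentially private statistical estimation. arXiv preprint, 2023.
\bibitem[NP05]{NP05} D.~Nualart and G.~Peccati. Central limit theorems for sequences of multiple stochastic integrals. \emph{Annals of Probability}, 2005.

\end{thebibliography}

\appendix
\section{Useful Inequalities}\label{app}

The following facts are standard; see~\cite{BLM13,Hoe63}.

\begin{lemma}[Symmetrization, Contraction, and Bounded Differences]\label{lem:uniform}
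Let $\psi$ be $2$-Lipschitz, with $\psi(0)=0$ and $|\psi|\le2J$. For i.i.d.\ $x_1,\dots,x_n\in\R^d$, with probability at least $1-\beta$,
$$\sup_{\|v\|\le3}\Big|\frac1n\sum_i\psi(\ip{x_i,v})-\E\psi(\ip{x_1,v})\Big|=O\left(\sqrt{\frac{\E\|x_1\|^2}{n}}+J\sqrt{\frac{\log(2/\beta)}{n}}\right).$$
\end{lemma}

\begin{lemma}[Donsker--Varadhan and Pinsker]\label{lem:dv}
For distributions $\nu,P$ on a finite set and any real function $F$, we have $\E_\nu F\le\KL(\nu\|P)+\log\E_Pe^F$. The total variation distance between $\nu$ and $P$ is at most $\sqrt{\KL(\nu\|P)/2}$.
\end{lemma}

\begin{lemma}[Hoeffding and Chernoff]\label{lem:tails}
If $H$ counts the marked items in $a$ draws without replacement from a population in which a fraction $p$ is marked, then $\E e^H\le(1+p(e-1))^a$. If $H$ is binomial with mean $h$, then $\Pr[H\ge8h]\le(e/8)^{8h}\le e^{-8h}$.
\end{lemma}

\begin{lemma}[Gaussian Tails]\label{lem:gauss}
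Let $\mathcal Q(t)=\Pr[\cN(0,1)\ge t]$. For $t\ge1$ and $h\ge0$,
$$\mathcal Q(t)\le e^{-t^2/2},\qquad\mathcal Q(2t)\le2\mathcal Q(t)^2,\qquad\mathcal Q(t-h)\le e^{2th}\mathcal Q(t).$$
\end{lemma}
The last two inequalities follow from log-concavity of $\mathcal Q$ and the bound $-\mathcal Q'(t)/\mathcal Q(t)\le t+1/t$.

\end{document}
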